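# Statistically Hiding Commitments from Any Post-Quantum One-Way Function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Any one-way function yields a statistically hiding commitment that binds classical senders. It has been open whether the same assumption, in its post-quantum form, yields a classical protocol that binds quantum senders. Recent work settles the case of one-way permutations. We settle the general case: every function that is one-way against quantum circuits with quantum advice yields a classical, statistically hiding bit commitment that is sum-binding and collapse-binding. The assumption is also necessary. The classical proof resamples a cheating sender's output by restoring its state, which is impossible for a quantum sender. We replace this step by *decoy resampling*. The reduction reads many randomly chosen output bits, one at a time, and uses them both to conceal the bit that it wants to control and to estimate that bit's distribution. As a consequence, post-quantum one-way functions suffice for classical statistical zero-knowledge arguments for NP against quantum adversaries.

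## 1 Introduction

Statistically hiding commitments entered cryptography in the 1980s as a way to prove statements while keeping the witness secret from any amount of later computation (Brassard et al., 1988). Identifying the assumption that they require took two decades. Naor et al. (1992) built them from one-way permutations, in what is now called the NOVY protocol. Haitner et al. (2009a) built them from arbitrary one-way functions, and Haitner et al. (2009b) gave a much simpler construction based on inaccessible entropy.

Two things change when the cheating sender has a quantum computer. First, the meaning of binding changes. A sender may hold a superposition of openings (Brassard et al., 1998), and may be able to open to either bit on demand without being able to produce both openings (Ambainis et al., 2014). The accepted requirements are therefore sum-binding and collapse-binding (Unruh, 2016a). Second, the classical security proofs fail. They run the sender repeatedly from the same state, and a quantum state cannot in general be copied.

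One response is to let the honest parties exchange quantum messages, in which case one-way functions suffice (Dumais et al., 2000; Koshiba and Odaira, 2011; Yan, 2022). Another is to keep the protocol classical and assume collapsing hash functions (Unruh, 2016a,b; Zhandry, 2022). The first needs quantum hardware, and the second needs a form of collision resistance.

The closest results are recent. Dupuis et al. (2026) prove that the NOVY protocol is sum-binding and collapse-binding, and derive perfect zero-knowledge arguments from post-quantum one-way permutations. Chevalier et al. (2026) prove a post-quantum interactive hashing theorem for general relations. However, the standard one-way permutations are broken by Shor's algorithm, so the general case matters in practice as well as in principle. Merkulov and Arnon (2026) record it as open. They ask whether arbitrary post-quantum one-way functions suffice even for the weaker requirement that no quantum sender can output two openings.

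The difficulty is that inaccessible entropy has no direct quantum counterpart. The classical argument shows that no efficient sender can output the bits of $(f(x),x)$ one at a time with their full entropy, conditioned on its own state. A quantum sender does exactly this by preparing a uniform superposition over $x$ and measuring one bit at a time. Its output is random, but this gives no way to steer the output toward a given image of $f$.

We show that arbitrary post-quantum one-way functions nevertheless suffice, with the strong notions of binding. Our protocol is a variant of that of Haitner et al. (2009b), and the contribution is its quantum analysis. The starting observation is that a sender who can equivocate must produce high-entropy output from *every* state in which it can still equivocate. We can therefore read one output bit, repair the sender's ability to equivocate in the manner of Chiesa et al. (2021), and find the entropy renewed. The repaired sender may remember which bit was read, so we place the relevant readings among random decoys. Dummy queries serve a related purpose in the flooding technique of Bitansky et al. (2022) and Huang and Kalai (2025), whose analysis rests on the adversary's bounded memory. Ours uses an exact change of measure, in which the decoys also estimate the unknown probabilities needed to reweight the sender's output.

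Section 2 fixes the model and presents the protocol. Section 3 states the security theorems and describes the reduction. Section 4 treats zero knowledge, and Section 5 lists the questions that remain. All theorems are proved in the appendix.

## 2 The Commitment Scheme

### 2.1 Setting and Notation

The security parameter is $n$, logarithms are binary, and $[r]=\{1,\dots,r\}$. An *adversary* is a family of polynomial-size quantum circuits with polynomial-size quantum advice. A polynomial-time function $f:\{0,1\}^n\to\{0,1\}^m$, with $m=m(n)$, is *post-quantum one-way* if every adversary finds a preimage of $f(x)$, for uniform $x$, with negligible probability.

In a commitment scheme, a classical polynomial-time sender with a bit $b$ interacts with a classical polynomial-time receiver, producing a transcript $\omega$. An opening $(b,o)$ is checked by a deterministic polynomial-time test that depends on $\omega$, and honest openings always pass. Every string of the prescribed length counts as a message.

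The scheme is *statistically hiding* if, for every unbounded receiver, the transcripts for $b=0$ and $b=1$ are at negligible statistical distance. This covers quantum receivers with auxiliary input, since their final state given the transcript does not depend on $b$.

A cheating sender keeps all of its workspace in a register $\mathsf S$. It computes each message by a circuit controlled by the transcript so far, and it ends the commit phase in a state $\rho_\omega$. To open to $\beta\in\{0,1\}$, it applies a unitary circuit $U_\beta$, which may depend on $\omega$, and submits a designated subregister. Let $V_\beta$ project that subregister onto valid openings of the form $(\beta,o)$, and put
$$\Pi_\beta=U_\beta^\dagger V_\beta U_\beta,\qquad \pi_\beta=\mathbb E\operatorname{tr}(\Pi_\beta\rho_\omega).$$
We use three notions of binding, each required of every adversary.

- The scheme is *$\delta$-binding* if $(\pi_0+\pi_1)/2\le 1-\delta$ for all large $n$.
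- It is *sum-binding* if $\pi_0+\pi_1\le1+\mathrm{negl}(n)$.
- It is *collapse-binding* if the following two experiments accept with negligibly different probabilities. The sender submits an opening register, which is tested with the projector $V_0+V_1$, and failure leads to rejection. The bit $b$ is then measured in one experiment and left alone in the other. The register is returned, and the sender decides whether to accept.

We call $\mathbb E\operatorname{tr}(\Pi_0\Pi_1\Pi_0\rho_\omega)$ the *switching probability*. It is the probability that a sender passes the test for $0$ and then the test for $1$.

The protocol uses universal one-way hash functions, in the following form.

**Fact 1** (Naor and Yung, 1989; Rompel, 1990; Haitner et al., 2010). *Suppose that post-quantum one-way functions exist, and let $t(n)$ be polynomially bounded and efficiently computable. Then there is an efficient family $\mathcal G$ of maps $\{0,1\}^t\to\{0,1\}^n$, indexed by uniformly random keys, with the following property. For every sequence of targets $y^0\in\{0,1\}^t$, every adversary given a random $g\in\mathcal G$ finds $y\ne y^0$ with $g(y)=g(y^0)$ with negligible probability.*

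The cited reductions are fully black-box and call the collision finder only on classical keys. They apply to our adversaries by using a fresh copy of the advice for each new key and storing the answers (see also Song, 2014).

### 2.2 The Protocol

Let $G(x)$ be the concatenation of $f(x)$ and $x$, of length $\ell=m+n$. Let $B\ge256$ be the least power of two that is at least $100\ell$, and set
$$A=B^{12},\quad r=B^{26},\quad t=r\ell,\quad \delta=B^{-25},\quad \Delta=\lceil n\sqrt{nt}\,\rceil,\quad k=rn-\Delta-3n .$$
We have not optimized these values. They satisfy $\Delta+3n+1\le B^{15}$ and $1\le k\le t$. Let $K=k+n$, and let $\mathcal H$ be an efficient $K$-wise independent family of maps $\{0,1\}^t\to\{0,1\}^k$.

The sender draws independent uniform seeds $x_{a,s}\in\{0,1\}^n$ for $2-\ell\le a\le A+1$ and $s\in[r]$. It arranges the strings $G(x_{a,s})$ in a staggered array, placing bit $d$ of $G(x_{a,s})$ in column $a+d-1$. For $i\in[A+1]$, column $y_i$ thus has $t$ positions $j=(d,s)\in[\ell]\times[r]$, and
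$$y_{i,(d,s)}=G(x_{i-d+1,s})_d .$$
By the chain rule, each column has entropy exactly $rn$ given the earlier ones, whatever the preimage structure of $f$.

> **Algorithm 1: The basic commitment**
>
> **Input:** the sender's bit $b$. The sender draws the seeds.
>
> **For** stage $i=1,\dots,A+1$:
> 1. The receiver sends a random $h_i\in\mathcal H$, and the sender returns $h_i(y_i)$.
> 2. The receiver sends a random $g_i\in\mathcal G$, and the sender returns $g_i(y_i)$.
> 3. The receiver says *stop* with probability $1/(2A)$, and otherwise says *continue*. At stage $A+1$ it always says *stop*.
> 4. On *continue*, the sender reveals $y_i$. On *stop*, it sends a uniform $u\in\{0,1\}^t$ and $c=b\oplus\langle u,y_i\rangle$, and the commit phase ends.
>
> **Opening:** the bit $b$ and all seeds. It is valid if, given $u$, it reproduces all of the sender's messages.

Each stage is the stopping stage with probability at least $1/(4A)$. The generator $G$, the equalization of entropy by shifts, the use of two kinds of hashing and the random stop all come from Haitner et al. (2009b). Their hashing step builds on Ding et al. (2004).

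## 3 Security

### 3.1 Hiding and Binding

The two hash values reveal $k+n$ bits about a column, which is safely less than its entropy. Hiding therefore needs no assumption.

**Theorem 1.** *For every receiver, the transcripts of Algorithm 1 for $b=0$ and $b=1$ are within statistical distance $(A+1)2^{1-n}$.*

The next theorem is the core of the paper.

**Theorem 2.** *If $f$ is post-quantum one-way, then Algorithm 1 is $\delta$-binding.*

This guarantee is weak, since it excludes only senders that almost always succeed. Sequential repetition strengthens it, and gives our main result.

**Theorem 3.** *Let $f$ be post-quantum one-way. Commit to $b$ by running Algorithm 1 independently $R=n/\delta$ times in sequence, and open by opening every run to $b$. This scheme is statistically hiding, and every adversary has negligible switching probability. In particular, the scheme is sum-binding and collapse-binding.*

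A sender that outputs valid openings to both bits can switch between them, so Theorem 3 also answers the weaker question of Merkulov and Arnon (2026). Related amplification theorems for parallel repetition are due to Bostanci et al. (2024) and Huang and Kalai (2025). Relations among the notions of binding are studied by Unruh (2016b) and Dall'Agnol and Spooner (2023). We prove directly what we need.

**Remark 1.** The assumption is necessary, by a standard argument (cf. Impagliazzo and Luby, 1989). Consider the map from $b$ and both parties' coins to the transcript, and suppose that an adversary inverts it with probability $\varepsilon$. By hiding, it returns a preimage with the opposite bit with probability at least $\varepsilon/2-\mathrm{negl}(n)$. A sender that commits honestly to a random bit and then runs the inverter has $\pi_0+\pi_1\ge1+\varepsilon/2-\mathrm{negl}(n)$.

### 3.2 Decoy Resampling

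To prove Theorem 2, we turn a sender that almost always equivocates into an inverter for $f$. The inverter selects one seed and tries to make the first $m$ bits revealed for it equal the challenge $z$. If the sender's messages remain consistent, the next $n$ bits are a preimage of $z$.

The inverter uses three operations, constructed in Lemma 1.

- $\mathrm{Probe}_j$ runs the next stage coherently, with the answer *continue*, and measures only position $j$ of the revealed column.
- $\mathrm{Finish}$ measures the rest of the stage's transcript and moves on.
- $\mathrm{Undo}$ instead returns to the start of the stage. It need not restore the sender's state, but it nearly preserves the sender's probability of equivocating later.

Put $T_0=tB^8$ and $T=BT_0$. In the *reference experiment*, each stage $i\in[A]$ draws $\tau_i$ uniformly from $[T]$ and makes $\tau_i$ probes at independent uniform positions. It undoes all but the last probe, which it finishes. This experiment favors no seed. We show that, at most positions, the revealed bit has nearly its honest conditional distribution, even given all earlier probes.

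The inverter makes the same kind of probes, and changes only the rule for finishing. Call a seed $(a,s)$ *interior* if $1\le a\le A-\ell+1$, so that all of its bits lie in columns $1,\dots,A$.

> **Algorithm 2: The inverter**
>
> **Input:** $z\in\{0,1\}^m$. Choose an interior seed $(a,s)$ uniformly.
>
> **For** $i=1,\dots,A$, with $d=i-a+1$:
>
> If $d\notin[m]$, run stage $i$ as in the reference experiment. Otherwise call a probe a *hit* if its position is $(d,s)$ and its outcome is $z_d$, and proceed as follows.
> 1. Make $T_0$ probes at independent uniform positions, undoing each. Let $C$ be the number of hits, and abort if $C=0$.
> 2. Draw $\theta$ uniformly from $[BC]$.
> 3. Continue probing at independent uniform positions. Finish the $\theta$-th further hit, and undo all other probes. Abort if no probe has been finished after $T$ probes in all.
>
> **Output:** the last $n$ bits revealed for the seed $(a,s)$.

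For a given history and a given target bit, this rule multiplies the reference probability by either zero or exactly $T_0/(tC)$. Now $tC/T_0$ estimates the probability of the bit $z_d$ given the preceding bits, which the inverter cannot compute directly. When we average over $z=f(x)$, the true conditional probability cancels against its estimate. The inverter's run is then close to the reference experiment, in which the sender is almost always consistent.

## 4 Zero-Knowledge Arguments

Combining Theorem 3 with the protocol of Blum (1986) and the rewinding lemma of Watrous (2009) gives the following.

**Corollary 1.** *If post-quantum one-way functions exist, then every language in NP has an interactive argument with classical polynomial-time parties and perfect completeness. It has negligible soundness error against quantum adversaries, and it is statistical zero-knowledge against polynomial-time quantum verifiers with quantum auxiliary input.*

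Dupuis et al. (2026) obtain perfect zero knowledge from permutations. Corollary 1 gives statistical zero knowledge from arbitrary one-way functions, matching the classical theorem of Haitner et al. (2009a).

## 5 Conclusion

Classical statistically hiding commitments that bind quantum senders exist if and only if post-quantum one-way functions exist. The proof rests on a way to resample and reweight the output of a quantum adversary whose state cannot be restored.

Several questions remain. Our protocol has a large polynomial number of rounds, whereas the optimal number for classical black-box constructions is $\Theta(n/\log n)$ (Haitner et al., 2009b, 2015). Our reductions use quantum advice, and we do not prove a version for uniform adversaries. We also do not know whether collision resistance alone gives a constant-round scheme with these binding properties.

## A Appendix: Proofs

A circuit that tests the register $\mathsf S$ can be described by an isometry $J$, which appends ancillas, followed by a projector $\Lambda$. Its *acceptance operator* is $X=J^\dagger\Lambda J$. We use two standard facts.

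**Fact 2** (Hamiltonian simulation; Gilyén et al., 2019). *Let $X$ be the acceptance operator of a polynomial-size circuit, and let $|\kappa|\le1$. Then $e^{i\kappa X}$ and its controlled version can be implemented to any inverse-polynomial error in diamond norm, using polynomially many gates and controlled calls to the circuit and its inverse.*

**Fact 3** (Marriott and Watrous, 2005). *Let $E=JJ^\dagger$. Start from $J\rho J^\dagger$ and measure $\Lambda,E,\Lambda,E,\dots$, regarding the initial state as an outcome $1$ of $E$. The outcomes have the following distribution. An eigenvalue $x$ of $X$ is drawn from the spectral distribution of $\rho$. Each outcome then repeats the preceding one with probability $x$, independently.*

For a string $w$ shorter than $\ell$, let $p(\cdot\mid w)$ be the law of the next bit of $G(x)$, for uniform $x$, given the prefix $w$. If $w$ is impossible, take this law to be uniform. Since $G$ is injective, for every $x$,
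$$\prod_{d=1}^{\ell}p\big(G(x)_d\mid G(x)_{<d}\big)=2^{-n}.\tag{1}$$

### A.1 Hiding

**Proof of Theorem 1.** We may assume that the receiver is deterministic. Fix a stage $i$. Let $Z$ consist of all bits in columns before $i$, including columns with nonpositive index, and let $P_Z$ be the law of $y_i$ given $Z$.

The $t$ positions of $y_i$ come from distinct seeds. Hence $-\log P_Z(y_i)$ is a sum of $t$ independent terms of the form $-\log p(G(x)_d\mid G(x)_{<d})$. By (1), each term lies in $[0,n]$, and the sum has mean $rn$. Call $y$ *light* if $P_Z(y)\le2^{-(rn-\Delta)}$. By Hoeffding's inequality, $y_i$ is light except with probability $\exp(-2\Delta^2/(tn^2))\le e^{-2n}$.

The value of $Z$ determines the transcript before stage $i$. Given $Z$, the pair of hash replies is a function $v(y_i)$ with at most $2^{k+n}$ values, and it determines whether the receiver stops. The transcripts that stop at stage $i$ therefore contribute at most
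$$\mathbb E_Z\sum_v\mathbb E_u\Big|\sum_{y:\,v(y)=v}P_Z(y)(-1)^{\langle u,y\rangle}\Big|$$
to the statistical distance. The strings that are not light contribute at most $e^{-2n}$. By Parseval's identity and Cauchy–Schwarz, the light strings contribute at most
$$\mathbb E_Z\sum_v\Big(\sum_{y\text{ light},\ v(y)=v}P_Z(y)^2\Big)^{1/2}\le\big(2^{k+n}\,2^{-(rn-\Delta)}\big)^{1/2}=2^{-n}.$$
Summing over the $A+1$ stages proves the theorem. ∎

### A.2 Weak Binding

We begin with two lemmas that hold for arbitrary states of the sender. The first is a form of the state repair of Chiesa et al. (2021). We prove it because we need the averaging channel in part (a) to be the same for all positions.

**Lemma 1.** *Let $F$ be the acceptance operator of a polynomial-size circuit on $\mathsf S$, and let $\eta\in(0,1)$ be inverse polynomial. Let $\mathcal U$ be a polynomial-size unitary circuit on $\mathsf S$ and fresh ancillas, whose measurement gives an outcome $\xi$ containing a string $y\in\{0,1\}^t$. Put $\kappa=\eta/2$.*

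*There are operations $\mathrm{Probe}_j$, $\mathrm{Finish}$ and $\mathrm{Undo}$, of polynomial size given controlled gates $e^{\pm i\kappa F}$, and a channel $\Phi$ independent of $j$, such that for every state $\rho$:*

*(a) $\mathrm{Probe}_j$ followed by $\mathrm{Finish}$ acts as $\Phi$, followed by $\mathcal U$ and the measurement of $\xi$. The probe's outcome is $y_j$. Moreover, $\operatorname{tr}(F\Phi(\rho))=\operatorname{tr}(F\rho)$.*

*(b) $\mathrm{Probe}_j$ followed by $\mathrm{Undo}$, averaged over outcomes, leaves a state $\rho'$ on $\mathsf S$ with $|\operatorname{tr}(F\rho')-\operatorname{tr}(F\rho)|\le\eta$.*

**Proof.** Let $\Omega=e^{i\kappa F}$ and $M=\lceil4/\kappa^2\rceil$. Let $Q$ be the least power of two for which $\gamma=2/\sqrt Q$ satisfies $(M+2)\gamma\le\kappa^2/2$.

Let $J$ append a clock register in the uniform superposition over $q\in\{0,\dots,Q-1\}$, together with the ancillas of $\mathcal U$. Define
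$$D=\sum_q|q\rangle\langle q|\otimes\Omega^q,\qquad E=JJ^\dagger,\qquad \Lambda=D\,\mathcal U^\dagger\,[y_j=1]\,\mathcal U D^\dagger,$$
where $[y_j=1]$ is the corresponding projector on the ancillas.

$\mathrm{Probe}_j$ applies $\mathcal UD^\dagger J$ and measures $y_j$. $\mathrm{Finish}$ measures the rest of $\xi$ and discards the clock. This gives (a), with
$$\Phi(\rho)=Q^{-1}\sum_q\Omega^{-q}\rho\,\Omega^q .$$

$\mathrm{Undo}$ first applies $D\,\mathcal U^\dagger$, so that the net effect so far is a measurement of $\Lambda$. It then measures $E,\Lambda,E,\dots$ until $E$ gives outcome $1$, making at most $M$ measurements of $E$. Finally it discards the clock and the ancillas. By Fact 3, the probability that $E$ never gives outcome $1$ is an average of $\lambda(1-\lambda)^{M-1}\le1/M$, where $\lambda=2x(1-x)$.

Let $\Sigma$ be the cyclic shift of the clock, and put $\Gamma=D\Sigma D^\dagger$. This unitary commutes with $\Lambda$, because $\Sigma$ commutes with $\mathcal U^\dagger[y_j=1]\,\mathcal U$. For $q<Q-1$ it maps $|q\rangle\otimes\psi$ to $|q+1\rangle\otimes\Omega\psi$. Therefore
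$$\|\Gamma J-J\Omega\|=\|\Gamma^\dagger J-J\Omega^\dagger\|\le\gamma .$$
It follows that $(I-E)\Gamma E$ and $E\Gamma(I-E)$ both have norm at most $\gamma$. So a measurement of $E$ changes the expectation of $\Gamma$ by at most $\gamma$, while a measurement of $\Lambda$ does not change it.

On states in the range of $E$, the expectations of $\Gamma$ and $\Omega$ differ by at most $\gamma$. We apply this at the start and on the successful branches, and bound the unsuccessful branch by its probability. This gives
$$|\operatorname{tr}(\Omega\rho')-\operatorname{tr}(\Omega\rho)|\le(M+2)\gamma+2/M\le\kappa^2 .$$
Take imaginary parts and use $\|\sin(\kappa F)-\kappa F\|\le\kappa^2/2$. We obtain $|\operatorname{tr}(F\rho')-\operatorname{tr}(F\rho)|\le2\kappa=\eta$. ∎

Now fix a cheating sender for Algorithm 1. Let $\omega$ be a transcript of $i-1$ stages, all continued. For $i\le i'\le A+1$, let $F_{\omega,i'}$ be the acceptance operator of the following test. Continue the protocol with honest hash keys, stop at stage $i'$, choose a uniform bit $\beta$, and accept if the sender *fails* to open to $\beta$.

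The second lemma says that a sender who can equivocate cannot reveal a column from a small set fixed in advance. It adapts the hashing argument of Haitner et al. (2009b), and it involves no rewinding.

**Lemma 2.** *There is a negligible function $\nu$ with the following property. Take any $i\le A$, any $\omega$ as above, any state $\rho$ on $\mathsf S$, and any $L\subseteq\{0,1\}^t$ with $|L|\le2^{k-1}$. If stage $i$ is run from $\rho$ with the answer* continue*, then*
$$\Pr[\,y_i\in L\text{ and }y_i\text{ agrees with both hash replies}\,]\le2\operatorname{tr}(F_{\omega,i}\rho)+\nu(n).$$

**Proof.** Consider a stage, a transcript up to the first hash reply of that stage, a state of $\mathsf S$ and a target $y^0$. Send a random $g$, stop, and ask for an opening to a uniform bit. Let $\nu_0(n)$ be the largest probability, over all these choices, that the sender outputs seeds whose current column $y$ satisfies $y\ne y^0$ and $g(y)=g(y^0)$. The maximizing choices can be given as advice, so $\nu_0$ is negligible by Fact 1.

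By $K$-wise independence, the probability that some fiber of $h_i$ contains $K$ elements of $L$ is at most $2^k(|L|2^{-k})^K\le2^{-n}$. Let $L'$ be the set of elements of $L$ in the fiber named by the first reply. This set is determined before $g_i$ is drawn.

Let $\mathcal E$ be the event that $|L'|<K$ and the second reply equals $g_i(y^0)$ for some $y^0\in L'$. On this event, fix the first such $y^0$. The probability in the lemma is at most $\Pr[\mathcal E]+2^{-n}$.

The event $\mathcal E$ is determined before the receiver's decision, so we may bound its probability in the experiment that stops at stage $i$. Given $\mathcal E$, the challenge satisfies $\beta\ne c\oplus\langle u,y^0\rangle$ with probability $1/2$. A valid opening to such a $\beta$ has a column $y\ne y^0$ with $g_i(y)=g_i(y^0)$. A union bound over $L'$ gives
$$\tfrac12\Pr[\mathcal E]\le\operatorname{tr}(F_{\omega,i}\rho)+K\nu_0 .$$
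Take $\nu=2K\nu_0+2^{-n}$. ∎

Suppose from now on that Theorem 2 is false. Then some sender fails to open to a uniform bit with probability less than $\delta$, for infinitely many $n$. Fix such an $n$, large enough that $\nu(n)\le\delta_1:=B^{-12}$.

For a transcript $\omega$ of $i-1$ continued stages, put
$$F_\omega=\frac1{A+1}\sum_{i'=i}^{A+1}F_{\omega,i'} .$$
This is the acceptance operator of a polynomial-size circuit controlled by $\omega$. In stage $i$ we apply Lemma 1 with $F=F_\omega$ and $\eta=\delta/(AT)$. The unitary $\mathcal U$ runs the stage with the answer *continue*, deferring the measurement of its transcript $\xi$. This defines the operations in Section 3.2. Until the last step of the proof, we treat the gates $e^{\pm i\kappa F}$ as exact.

The *record* of the reference experiment lists, for each stage $i\in[A]$:

- the time $\tau_i$;
- the positions and outcomes $(j_\sigma,b_\sigma)$ of the probes $\sigma<\tau_i$;
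- the stage transcript.

We omit the position of the finished probe, which has no effect by Lemma 1(a). Let $W_i$ be the record just before that probe, including $\tau_i$. Call the full record *consistent* if some choice of seeds reproduces all of the sender's messages in the $A$ stages.

A *cell* is a pair $(i,j)$ of a stage $i\in[A]$ and a position $j$. It is *interior* if it belongs to an interior seed. Exactly $r\ell(\ell-1)\le t\ell$ of the $At$ cells are not interior.

For an interior cell, let $p_{ij}=p(\cdot\mid w)$, where $w$ consists of the bits revealed earlier for the same seed. For any other cell, let $p_{ij}$ be uniform. In both cases $p_{ij}$ is determined at the start of stage $i$. Let $\mu_{ij}$ be the law of $y_{ij}$ given $W_i$, and put
$$\varepsilon_{ij}=\mathbb E\,|\mu_{ij}(1)-p_{ij}(1)| .$$

**Lemma 3.** *In the reference experiment, the record is inconsistent with probability at most $\delta_1$, and the average of $\varepsilon_{ij}$ over all cells is at most $B^{-5}$.*

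**Proof.** Each stopping stage has probability at least $1/(4A)$, so initially $\operatorname{tr}(F_\emptyset\rho)\le4\delta$. We track the expectation of $\operatorname{tr}(F_\omega\rho)$ through the experiment.

An undone probe increases it by at most $\eta$, and $\Phi$ preserves it. Running stage $i$ removes the nonnegative term $i'=i$ and preserves the expectation of every other term. The expectation therefore never exceeds $4\delta+AT\eta=5\delta$.

Let $\rho_i$ be the state given $W_i$, after applying $\Phi$, and let $\rho_{A+1}$ be the final state given the full record. For every $i\le A+1$,
$$\mathbb E\operatorname{tr}(F_{\omega,i}\rho_i)\le5(A+1)\delta\le\delta_1.\tag{2}$$
After an inconsistent record no opening is valid. The case $i=A+1$ of (2) thus proves the first claim.

For $i\le A$, let $L$ be the set of columns whose probability given $W_i$ is at least $2^{1-k}$. Then $|L|\le2^{k-1}$. A column that disagrees with its hash replies makes the record inconsistent. Applying Lemma 2 conditionally on $W_i$, and then (2), gives
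$$\Pr[y_i\in L]\le\delta_1+2\delta_1+\nu\le4\delta_1 .$$
By subadditivity of Shannon entropy,
$$\sum_jH(y_{ij}\mid W_i)\ge H(y_i\mid W_i)\ge(1-4\delta_1)(k-1)\ge k-1-4\delta_1t.\tag{3}$$

Put $\alpha=B^{-11}$ and $\tilde p_{ij}=(1-\alpha)p_{ij}+\alpha/2$. On a consistent record, (1) shows that each interior seed contributes exactly $n$ to $\sum_{i,j}-\log p_{ij}(y_{ij})$, and each other cell contributes $1$. Passing to $\tilde p_{ij}$ adds at most $-\log(1-\alpha)\le2\alpha$ per cell. On any record, $-\log\tilde p_{ij}(y_{ij})\le\log(2/\alpha)$. Hence
$$\mathbb E\sum_{i,j}-\log\tilde p_{ij}(y_{ij})\le Arn+t\ell+2\alpha At+\delta_1At\log(2/\alpha).\tag{4}$$

Since $\tilde p_{ij}$ is determined by $W_i$, the left side of (4) equals
$$\sum_{i,j}\big[H(y_{ij}\mid W_i)+\mathbb E\,\mathrm{KL}(\mu_{ij}\|\tilde p_{ij})\big].$$
Subtract (3), summed over $i$, and divide by $At$:
$$\frac1{At}\sum_{i,j}\mathbb E\,\mathrm{KL}(\mu_{ij}\|\tilde p_{ij})\le\frac{\Delta+3n+1}{t}+\frac\ell A+2\alpha+\delta_1\big(4+\log(2/\alpha)\big)\le5B^{-11}.$$
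The last step uses $5+11\log B\le B$. By the inequalities of Pinsker and Jensen, the average of $\varepsilon_{ij}$ is at most $\sqrt{5B^{-11}}+\alpha\le B^{-5}$. ∎

We next show that the decoys estimate $p_{ij}$ well. For a cell $(i,j)$ and a bit $b$, consider the undone probes of stage $i$ with $(j_\sigma,b_\sigma)=(j,b)$. Let $C_b$ count those with $\sigma\le T_0$, and let $C_b'$ count those with $\sigma>T_0$. Call the cell *good* if $\tau_i>T_0$ and, for $b=y_{ij}$,
$$C_b'<BC_b\qquad\text{and}\qquad p_{ij}(b)\ge\Big(1-\frac1B\Big)\frac{tC_b}{T_0}.\tag{5}$$

**Lemma 4.** *In the reference experiment, the cell $(i,j)$ fails to be good with probability at most $3/B+13B^3\varepsilon_{ij}$.*

**Proof.** Write $p=p_{ij}$ and $\varepsilon=\varepsilon_{ij}$. The undone probes of stage $i$ are distributed as the first $\tau_i-1$ probes in a run of $T$ undone probes that is independent of $\tau_i$. Enlarge the classical probability space to include the record of this whole run.

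Let $\mu^\sigma$ be the law of the outcome of $\mathrm{Probe}_j$ at time $\sigma$, given the earlier stages and the first $\sigma-1$ probes. Lemma 1(a) gives $\mu_{ij}=\mu^{\tau_i}$. Since $\tau_i$ is uniform and independent of the run,
$$\sum_{\sigma=1}^T\mathbb E|\mu^\sigma(1)-p(1)|=T\varepsilon .$$

For an interval $I\subseteq[T]$, let $N_b(I)$ count the times $\sigma\in I$ with $(j_\sigma,b_\sigma)=(j,b)$. The variables
$$t\,\mathbf 1[(j_\sigma,b_\sigma)=(j,b)]-\mu^\sigma(b)$$
are martingale differences with second moments at most $t$. Therefore
$$\mathbb E\big|tN_b(I)-|I|\,p(b)\big|\le T\varepsilon+\sqrt{t|I|}.$$

Apply this to $I_0=[T_0]$ and $I_1=[T]\setminus I_0$. For each $b$, the two quantities
$$\frac{tN_b(I_0)}{T_0}-p(b)\qquad\text{and}\qquad\frac{tN_b(I_1)}{T}-\Big(1-\frac1B\Big)p(b)$$
have expected absolute value at most $B\varepsilon+B^{-4}$. By Markov's inequality, all four quantities are less than $1/(3B^2)$ in absolute value, except with probability $12B^3\varepsilon+12B^{-2}$.

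Next, $\Pr[\tau_i\le T_0]=1/B$. At most one bit $b$ has $p(b)<1/B$, so $\Pr[p(y_{ij})<1/B]\le1/B+\varepsilon$. These three exceptional events have total probability at most $3/B+13B^3\varepsilon$.

Outside them, take $b=y_{ij}$. Then $C_b=N_b(I_0)$, $C_b'\le N_b(I_1)$ and $p(b)\ge1/B$. Consequently
$$\frac{tC_b'}{T}<p(b)-\frac{2}{3B^2}<\frac{tC_b}{T_0}<p(b)\Big(1+\frac1{3B}\Big).$$
Since $T=BT_0$, both inequalities in (5) follow. ∎

**Proof of Theorem 2.** Fix the seed chosen by Algorithm 2. A run that does not abort has a record of the same form as a reference record, with $\tau_i$ the time of the finished probe. We compare the probability of a given record $W$ in the two experiments.

In either experiment, this probability is a product of classical selection probabilities, multiplied by the trace of a composition of completely positive maps applied to the sender's initial state. The maps are the same in both experiments. For undone probes this holds because positions and outcomes are recorded. For finished probes it follows from Lemma 1(a).

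The selection probabilities differ only in the $m$ stages that Algorithm 2 steers. Consider such a stage $i$, with $j=(d,s)$ and $b=y_{ij}$. The reference experiment selects the recorded time and positions with probability $T^{-1}t^{-(\tau_i-1)}$.

Suppose that $z_d=b$, $\tau_i>T_0$ and $C_b'<BC_b$. Algorithm 2 produces the same entry exactly when it selects the same earlier positions, selects $j$ at time $\tau_i$, and draws $\theta=C_b'+1$. These choices have probability $t^{-\tau_i}(BC_b)^{-1}$. The ratio of the two selection probabilities is
$$\frac{T}{tBC_b}=\frac{T_0}{tC_b}.\tag{6}$$

Now let $W$ be a consistent record in which all cells of the chosen seed are good. The bits revealed for that seed equal $G(x)$ for some $x$. The challenge $z$, which is the image of a uniform input, equals $f(x)$ with probability $\prod p_{ij}(y_{ij})$, the product being over the $m$ steered cells. By (5) and (6),
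$$\Pr[z=f(x)\text{ and Algorithm 2 has record }W]=\Pr\nolimits_{\rm ref}[W]\prod\frac{p_{ij}(y_{ij})\,T_0}{t\,C_{y_{ij}}}\ge\Big(1-\frac1B\Big)^m\Pr\nolimits_{\rm ref}[W].$$
The last factor $(1-1/B)^m$ is at least $0.99$, and on this event Algorithm 2 outputs a preimage of $z$.

It remains to bound the reference probability of such records. At least half of all cells are interior, so by Lemma 3 the average of $\varepsilon_{ij}$ over interior cells is at most $2B^{-5}$. By Lemma 4, a uniform interior seed has a cell that is not good with probability at most
$$\ell\Big(\frac3B+\frac{26}{B^2}\Big)\le\frac{4\ell}B\le0.04 .$$
Summing over $W$ and averaging over the seed, Algorithm 2 inverts $f$ with probability at least $0.99\,(0.96-\delta_1)\ge0.95$.

The algorithm uses polynomially many gates $e^{\pm i\kappa F}$. By Fact 2, we can implement them, and the uniform choices, with total error at most $0.05$. We obtain a polynomial-size adversary that inverts $f$ with probability at least $0.9$ for infinitely many $n$. This contradicts one-wayness. ∎

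### A.3 Amplification

**Lemma 5.** *Let $X$ be the acceptance operator of a circuit, and let $N\ge2$. Using $O(N)$ calls to the circuit and its inverse on one copy of $\rho$, one can reach an accepting state of the circuit, except with probability $\operatorname{tr}((I+NX)^{-1}\rho)$.*

**Proof.** Measure $\Lambda,E,\Lambda,\dots$ until $\Lambda$ gives outcome $1$, making at most $N$ measurements of $\Lambda$. By Fact 3, the failure probability at eigenvalue $x$ is
$$(1-x)\big(1-2x(1-x)\big)^{N-1}.$$
For $x\le1/2$ this is at most $(1-x)^N$. For $x>1/2$ it is at most $(1-x)x^{N-1}\le1/(2N)$. Both bounds are at most $1/(1+Nx)$. ∎

**Proof of Theorem 3.** Replacing the committed bit in one run at a time, Theorem 1 bounds the statistical distance by $R(A+1)2^{1-n}$. This is negligible.

For binding, fix a cheating sender for the repeated scheme, and let $\omega$ be a transcript of its first $s$ runs. Consider two circuits that begin by simulating both parties in the remaining runs.

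- The first then measures $\Pi_0$, applies $U_1$ and measures $V_1$. It accepts if both tests pass. Let $X_\omega$ be its acceptance operator.
- The second applies $U_0$ and measures $V_0$. Let $Y_\omega$ be its acceptance operator.

From an accepting state of the first circuit one can read a valid opening of every run to $1$. From an accepting state of the second one can read a valid opening of every run to $0$. Also $X_\omega\le Y_\omega$, since $\Pi_0\Pi_1\Pi_0\le\Pi_0$.

Let $v_s$ be the maximum of $\|X_\omega\|$ over transcripts of $s$ runs. Then $v_R\le1$, and the switching probability is at most $v_0$.

Fix a polynomial $N\ge2$. Starting from a transcript $\omega$ of $s<R$ runs and a state $\rho$, let $(\omega',\rho')$ be the result of one more run with the honest receiver. We claim that, for all large $n$ and all $s,\omega,\rho$,
$$\mathbb E\operatorname{tr}\big((I+NX_{\omega'})^{-1}\rho'\big)\ge\delta.\tag{7}$$

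Otherwise, give a violating triple as advice to the following sender for Algorithm 1. It plays run $s+1$ against the real receiver. To open to $1$, it applies Lemma 5 to $X_{\omega'}$. To open to $0$, it applies Lemma 5 to $Y_{\omega'}$. Inversion reverses the order of positive definite operators, so $(I+NY_{\omega'})^{-1}\le(I+NX_{\omega'})^{-1}$. For either bit this sender fails with probability less than $\delta$, for infinitely many $n$. This contradicts Theorem 2, and proves (7).

Choose $\omega$ and $\rho$ with $\operatorname{tr}(X_\omega\rho)=v_s$, so that $\mathbb E\operatorname{tr}(X_{\omega'}\rho')=v_s$. For $0\le x\le v$,
$$x+\frac v{1+Nx}=v+x-\frac{vNx}{1+Nx}\le v+\frac x{1+Nx}\le v+\frac1N .$$
Apply this to the spectrum of $X_{\omega'}$, with $v=v_{s+1}$, and use (7). We obtain
$$v_s\le(1-\delta)v_{s+1}+\frac1N,\qquad\text{and hence}\qquad v_0\le e^{-n}+\frac1{N\delta}.$$
The polynomial $N$ was arbitrary, so $v_0$ is negligible.

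For sum-binding, let $\psi$ purify $\rho_\omega$. Then $\|\Pi_1\psi\|\le\|\Pi_1\Pi_0\psi\|+\|(I-\Pi_0)\psi\|$. Squaring gives
$$\|\Pi_0\psi\|^2+\|\Pi_1\psi\|^2\le1+3\|\Pi_1\Pi_0\psi\|.\tag{8}$$
Averaging over $\omega$ yields $\pi_0+\pi_1\le1+3\sqrt{v_0}$.

For collapse-binding, let $\psi$ purify the state in which the sender submits its opening register, and let $P$ be its final accepting projector. Given the transcript, the two acceptance probabilities differ by
$$|2\operatorname{Re}\langle\psi|V_1PV_0|\psi\rangle|\le2\|V_1PV_0\psi\|=\|V_1(I-2P)V_0\psi\|,$$
where we used $V_1V_0=0$. The mean square of the right side is the switching probability of the sender with $U_0=I$ and $U_1=I-2P$. It is therefore negligible. ∎

### A.4 Zero Knowledge

We use the following consequence of the rewinding lemma of Watrous (2009). Suppose that a polynomial-size quantum circuit declares success with probability $1/2\pm\mathrm{negl}(n)$ on every input state. Then its output conditioned on success can be produced in polynomial size, from one copy of the input, up to negligible trace distance.

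**Proof of Corollary 1.** It suffices to treat graph Hamiltonicity, with $n$ at least the instance size. The prover permutes the vertices at random and commits in turn to the entries of the adjacency matrix, using Theorem 3. The verifier sends a uniform bit. On $0$, the prover reveals the permutation and opens all entries. On $1$, it opens to $1$ the entries of a Hamiltonian cycle. The protocol is repeated $n$ times in sequence, and completeness is immediate.

*Soundness.* Let the graph be non-Hamiltonian, and consider one repetition. Let $P_0$ and $P_1$ be the projectors onto the prover giving a valid answer to each challenge. Measure $P_0$ and then $P_1$. We show that both succeed with negligible probability.

After $P_0$ succeeds, insert measurements of the opened matrix entries, one at a time. By collapse-binding, each insertion changes the probability that both tests succeed by a negligible amount. The measured matrix describes a non-Hamiltonian graph. A valid answer to challenge $1$ must therefore open to $1$ some entry that was just validly opened to $0$. For each entry, the probability of this event is at most the switching probability of an adversary against that commitment. A union bound over the entries proves the claim.

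By (8), applied to $P_0$ and $P_1$, one repetition accepts with probability at most $1/2+\mathrm{negl}(n)$. The prover's state can be given as advice, so this bound holds uniformly over the histories of earlier repetitions. The total soundness error is negligible.

*Zero knowledge.* For one repetition, the simulator guesses the challenge uniformly. For guess $0$, it commits to a randomly permuted copy of the graph. For guess $1$, it commits to the all-ones matrix and prepares to open a uniform Hamiltonian cycle. It declares success if the guess is right.

By statistical hiding, it succeeds with probability $1/2\pm\mathrm{negl}(n)$ on every auxiliary state. The real and simulated answers to challenge $0$ have the same distribution. For challenge $1$, the cycle is uniform in both cases, and given the cycle only unopened commitments differ. Hiding thus shows that the view conditioned on success is at negligible trace distance from the real view.

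The rewinding lemma gives a simulator for one repetition. Applying it to the $n$ repetitions in turn simulates the whole protocol. ∎
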